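\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\w{{\mathbf w}}
\def\v{{\mathbf v}}
\def\a{{\mathbf a}}
\def\A{{\mathbf A}}
\def\F{{\mathbf F}}
\def\g{{\mathbf g}}
\def\s{{\mathbf s}}
\def\n{{\mathbf n}}
\def\0{{\mathbf 0}}
\def\bxi{{\boldsymbol\xi}}
\def\bet{{\boldsymbol\eta}}
\def\bze{{\boldsymbol\zeta}}
\def\cF{{\mathcal F}}
\def\cM{{\mathcal M}}

\begin{document}

\title{On the plane steady Navier--Stokes flow with a prescribed force and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider steady Navier--Stokes flows past plane obstacles when the force on the obstacles is given and the velocity at infinity is unknown. For the Stokes equations this problem has no solution unless the force is zero. We prove that the nonlinear problem has a solution with finite Dirichlet integral for every force, without smallness or symmetry assumptions. As an application, we obtain steady free falls of plane bodies of arbitrary weight. For large forces we do not exclude that the velocity at infinity vanishes. With the no-slip condition, such a flow would be a counterexample to Amick's uniqueness conjecture.
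\end{abstract}

\section{Introduction and main results}

We consider the system
\begin{equation}\tag{NS}\label{NS}
-\Delta\w+(\w\cdot\nabla)\w+\nabla p=\0,\qquad \nabla\cdot\w=0\qquad\text{in }\Omega=\R^2\setminus K .
\end{equation}
Here $K$ is the union of the pairwise disjoint closures of finitely many bounded, simply connected $C^2$ domains $K_i$. We fix $R_0\ge1$ with $K\subset B_{R_0}$, where $B_r=\{|z|<r\}$ and $S_r=\partial B_r$. A $D$-solution is a solution with
$$D(\w):=\int_\Omega|\nabla\w|^2<\infty .$$
Every $D$-solution has a uniform limit $\w_\infty$ at infinity \cite{KPR19}.

The classical problem prescribes this limit:
\begin{equation}\tag{OBS}\label{OBS}
\w|_{\partial\Omega}=\0,\qquad \w(z)\to\w_\infty\quad\text{as }|z|\to\infty .
\end{equation}
Finn and Smith \cite{FS67} solved it for small $\w_\infty\ne\0$. For large $\w_\infty$ it is open. Leray's method \cite{L33} produces a nontrivial $D$-solution \cite{KPR21}, whose limit is known to be the prescribed one at small Reynolds numbers \cite{KR22}. Zhang \cite{Z26} proved the same when the upper limit of the Dirichlet integrals of the approximations is below $8\pi|\w_\infty|^2$. A related open question goes back to Amick \cite{A88}: is $\w\equiv\0$ the only $D$-solution of \eqref{NS}, \eqref{OBS} with $\w_\infty=\0$? We call the positive answer \emph{Amick's conjecture}.

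In sedimentation or towing it is the force that is known. Let $\mathbb T=-p\mathbb I+\nabla\w+\nabla\w^T$ and $(x,y)^\bot=(-y,x)$. The force and the torque on the obstacles are
$$
\cF(\w)=\int_{S_r}(\mathbb T-\w\otimes\w)\n\,ds,\qquad
\cM(\w)=\int_{S_r}z^\bot\cdot(\mathbb T-\w\otimes\w)\n\,ds ,
$$
and they do not depend on $r\ge R_0$. Given boundary data $\a$ and a vector $\F\in\R^2$, we look for a $D$-solution with
\begin{equation}\tag{FOR}\label{FOR}
\w|_{\partial\Omega}=\a,\qquad \cF(\w)=\F .
\end{equation}

In three dimensions, problems of this type are covered by the energy method, because the Dirichlet integral controls the velocity of the body relative to infinity \cite{W73,S87,G02}. In the plane this control is lost. In fact, a Stokes flow with $\F\neq\0$ grows logarithmically and has infinite Dirichlet integral, which is the Stokes paradox. We know of no earlier existence theorem for \eqref{FOR} with forces of arbitrary size.

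We use the following known estimate. Here $\bar\w(r)$ is the mean value of $\w$ over $S_r$.

\begin{theorem}[{Korobkov and Ren, see \cite[Theorem 2]{KR25}}]\label{basic}
Let $\w$ be a $D$-solution of the Navier--Stokes equations in the annulus $r_1<|z|<r_2$, and let $m=\max_{[r_1,r_2]}|\bar\w(r)|>0$. Then, with a universal constant $C_*$,
$$
|\bar\w(r_2)-\bar\w(r_1)|^2\le C_*\ln\Bigl(2+\frac1{r_1m}\Bigr)\int_{r_1<|z|<r_2}|\nabla\w|^2 .
$$
\end{theorem}

Our main result shows that inertia removes the paradox for every force.

\begin{theorem}[\bf existence for an arbitrary force]\label{main}
Let $\a\in W^{1/2,2}(\partial\Omega)$ have zero flux through each $\partial K_i$. Then for every $\F\in\R^2$ the problem \eqref{NS}, \eqref{FOR} has a $D$-solution, and
$$D(\w)\le C(\Omega,\a)\,(1+|\F|^2).$$
\end{theorem}

For the no-slip condition we can say more about the limit. Put
$$\ell(t)=\ln(2+1/t),\qquad t>0.$$

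\begin{theorem}\label{noslip}
Let $\a=\0$ and $\F\ne\0$. Let $\w$ be a solution obtained in the proof of Theorem~\ref{main}. Then one of the following holds, with positive constants $c$, $C$, $F_0$ depending only on $\Omega$.
\begin{itemize}
\item[(i)] $\w_\infty\ne\0$, and
$$D(\w)=\F\cdot\w_\infty,\qquad |\w_\infty|\le C|\F|\,\ell(|\F|).$$
If $|\F|\le F_0$, then also $|\w_\infty|\ge c|\F|\,\ell(|\F|)$.
\item[(ii)] $\w_\infty=\0$, $|\F|>F_0$, and $0<D(\w)\le C_*|\F|^2$. In this case Amick's conjecture fails in $\Omega$.
\end{itemize}
\end{theorem}

Galdi \cite{G99} reduced the existence of symmetric flows at arbitrarily large Reynolds numbers to uniqueness for the problem with zero data. Theorem~\ref{noslip} gives such a reduction for obstacles of any shape.

\begin{corollary}\label{cor}
Suppose that Amick's conjecture holds in $\Omega$. Then every $\F\ne\0$ is the force of a $D$-solution of \eqref{NS}, \eqref{OBS} with $\F\cdot\w_\infty>0$, and $|\w_\infty|\to\infty$ as $|\F|\to\infty$. In particular, \eqref{OBS} is solvable at arbitrarily large Reynolds numbers.
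\end{corollary}

We do not exclude alternative (ii), so these results do not solve \eqref{OBS} at large Reynolds numbers. Theorem~\ref{main} and Theorem~\ref{fall} below do not assume the conjecture.

\subsection{Applications to the steady free fall}

Let $K$ be a rigid body that falls without rotating. In the frame of the body the unknowns are the flow $\w$ and the direction of gravity $\g$, with $|\g|=1$. The body moves with velocity $-\w_\infty$.

Let $W\in\R$ be the weight of the body minus the buoyancy. The joint torque of weight and buoyancy about the origin is $\s^\bot\cdot\g$. Here $\s\in\R^2$ is the weight times the centre of mass, minus the buoyancy times the centroid of $K$. After the hydrostatic pressure is subtracted, a \emph{steady fall} is a pair $(\w,\g)$ such that $\w$ is a $D$-solution of \eqref{NS} and
\begin{equation}\tag{FALL}\label{FALL}
\w|_{\partial\Omega}=\0,\qquad \cF(\w)+W\g=\0,\qquad \cM(\w)+\s^\bot\cdot\g=0 .
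\end{equation}
The three-dimensional existence theory is due to Weinberger \cite{W73} and Serre \cite{S87}. For plane bodies we obtain the following.

\begin{theorem}\label{fall}
Let $W\in\R$ be arbitrary. A steady fall exists in each of the following cases.
\begin{itemize}
\item[(a)] $K$ is symmetric about the $x$-axis and $\s$ is parallel to this axis. Then $\w$ can be taken symmetric, and $\g$ can be either of $(\pm1,0)$.
\item[(b)] $K$ is arbitrary and $|\s|>C(\Omega)(1+W^2)$. Then there are steady falls with at least two different directions $\g$.
\end{itemize}
If $W\ne0$, the alternative of Theorem~\ref{noslip} holds with $\F=-W\g$.
\end{theorem}

We briefly describe the method. We use Leray's invading domains, but the constant velocity $\bxi$ on the outer circle is an unknown, determined by the force. The energy identity then contains the work $\F\cdot\bxi$. For general vector fields this work is not bounded by the Dirichlet integral uniformly in the radius, but for solutions it is, by Theorem~\ref{basic}. Guillod, Korobkov and Ren \cite{GKR23} used such an estimate in the same way to control the work of a given body force in the whole plane. The advantage of \eqref{FOR} over \eqref{OBS} is that the force can be computed on a fixed circle, so it is preserved under local convergence.

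Section~\ref{prel} collects auxiliary facts, and Section~\ref{proofs} contains the proofs.

\section{Preliminaries}\label{prel}

\subsection{Functions with finite Dirichlet integral}

Write $\Omega_R=\Omega\cap B_R$. If $\v\in W^{1,2}(\Omega_R)$ vanishes on $\partial\Omega$, then
\begin{equation}\label{circle}
\frac1r\int_{S_r}|\v|^2\,ds\le C(\Omega)\ln(2r)\int_{\Omega_r}|\nabla\v|^2,\qquad R_0\le r\le R .
\end{equation}
For $r=R_0$ this follows from the Poincar\'e and trace inequalities. For larger $r$, integrate along rays and apply the Cauchy--Schwarz inequality.

\begin{lemma}[Leray--Hopf extension, see \cite{G11}]\label{hopf}
Let $\a\in W^{1/2,2}(\partial\Omega)$ have zero flux through each $\partial K_i$, and let $\varepsilon>0$. There is a solenoidal field $\A\in W^{1,2}(\Omega)$, supported in $B_{R_0}$, such that $\A|_{\partial\Omega}=\a$ and
$$
\bigl\||\A|\,|\v|\bigr\|_{L^2(\Omega)}\le\varepsilon\|\nabla\v\|_{L^2(\Omega_{R_0})}
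$$
for all $\v\in W^{1,2}(\Omega_{R_0})$ vanishing on $\partial\Omega$.
\end{lemma}

\subsection{The force and the torque}

Let $\bze$ be a smooth solenoidal field that vanishes in $B_{R_0}$ and equals $\bxi+\sigma z^\bot$ outside $B_L$, where $\bxi\in\R^2$ and $\sigma\in\R$. Such a field is obtained by cutting off the stream function. Multiplying $\operatorname{div}(\mathbb T-\w\otimes\w)=\0$ by $\bze$ and integrating over $B_L\setminus B_{R_0}$ gives
\begin{equation}\label{rigid}
\cF(\w)\cdot\bxi+\sigma\cM(\w)=\int_{B_L\setminus B_{R_0}}\bigl(\nabla\w+\nabla\w^T-\w\otimes\w\bigr):\nabla\bze .
\end{equation}
If $\sigma=0$, then $\nabla\bze$ has compact support, and an integration by parts gives $\int\partial_jw_i\,\partial_i\zeta_j=0$. Hence in this case
\begin{equation}\label{force}
\cF(\w)\cdot\bxi=\int\nabla\w:\nabla\bze-\int(\w\cdot\nabla)\bze\cdot\w .
\end{equation}
By \eqref{rigid} and the compact embedding $W^{1,2}\subset L^4$, both $\cF$ and $\cM$ are continuous under weak convergence of solutions in $W^{1,2}(\Omega_{2R_0})$.

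\begin{lemma}\label{forcebound}
Let $\w$ solve \eqref{NS} in $\Omega_R$, $R>2R_0$, and vanish on $\partial\Omega$. Put $D=\int_{\Omega_R}|\nabla\w|^2$. Then
\begin{equation}\label{FM}
|\cF(\w)|+|\cM(\w)|\le C(\sqrt D+D).
\end{equation}
Moreover, if $4R_0^2\le L<R$, then
\begin{equation}\label{Flog}
|\cF(\w)|\le C\sqrt{\frac D{\ln L}}+CLD .
\end{equation}
The constants depend only on $\Omega$.
\end{lemma}

\begin{proof}
Estimate \eqref{FM} follows from \eqref{rigid} with $L=2R_0$ and from \eqref{circle}.

For \eqref{Flog}, fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Let $|\bxi|=1$, and multiply the linear stream function of the constant field $\bxi$ by
$$\chi\Bigl(\frac{\ln(|z|/R_0)}{\ln(L/R_0)}\Bigr).$$
The corresponding field $\bze$ satisfies $|\nabla\bze|\le C/(|z|\ln L)$, and $\nabla\bze$ is supported in $R_0\le|z|\le L$. Therefore $\|\nabla\bze\|_{L^2}^2\le C/\ln L$. By \eqref{circle},
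$$
\int|\w|^2|\nabla\bze|\le\frac{CD}{\ln L}\int_{R_0}^L\ln(2r)\,dr\le CLD .
$$
Inserting both bounds into \eqref{force} gives \eqref{Flog}.
\end{proof}

\subsection{Solutions with a nonzero limit}

Sazonov \cite{Sa99} proved that a $D$-solution with $\w_\infty\ne\0$ is physically reasonable, so it has the wake asymptotics found by Smith \cite{Sm65}; see also \cite[Chapter XII]{G11}. We need only the following consequence. After a constant is added to $p$,
\begin{equation}\label{Ls}
\w-\w_\infty,\ p\ \in\ L^s(\R^2\setminus B_{R_0})\qquad\text{for every }s>3 .
\end{equation}

\begin{lemma}\label{energy}
Let $\w$ be a $D$-solution of \eqref{NS}, \eqref{OBS} with $\w_\infty\neq\0$. Then $D(\w)=\cF(\w)\cdot\w_\infty$. If $|\w_\infty|\le\lambda$, then $D(\w)\le C(\Omega,\lambda)$.
\end{lemma}

\begin{proof}
Let $\bze\in W^{1,2}_{\rm loc}(\overline\Omega)$ be solenoidal, vanish on $\partial\Omega$, and equal $\w_\infty$ outside some disk. Test \eqref{NS} with $\chi_R(\w-\bze)$, where $\chi_R$ is a standard cutoff equal to $1$ in $B_R$ and to $0$ outside $B_{2R}$. The terms containing $\nabla\chi_R$ are bounded by
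$$
\frac CR\int_{B_{2R}\setminus B_R}|\w-\w_\infty|\bigl(|\w-\w_\infty|+|p|+|\nabla\w|\bigr).
$$
By \eqref{Ls} with $s=7/2$ and H\"older's inequality, this is $O(R^{-1/7})$. Also $\int(\w\cdot\nabla)\bze\cdot\bze=0$, because $\w$ has zero flux through large circles. Letting $R\to\infty$, we obtain
\begin{equation}\label{en}
D(\w)=\int\nabla\w:\nabla\bze-\int(\w\cdot\nabla)\bze\cdot\w .
\end{equation}
Choosing $\bze$ as in \eqref{force} proves the first assertion.

For the second, let $\A_1,\A_2$ be the extensions of the constant data $(1,0)$ and $(0,1)$ given by Lemma~\ref{hopf} with $\varepsilon=1/(4\lambda)$. Put
$$\A=w_{\infty1}\A_1+w_{\infty2}\A_2,\qquad \bze=\w_\infty-\A.$$
Then
$$
\Bigl|\int(\w\cdot\nabla)\bze\cdot\w\Bigr|=\Bigl|\int(\w\cdot\nabla)\w\cdot\A\Bigr|\le\tfrac12D(\w).
$$
So \eqref{en} gives $D(\w)\le4\|\nabla\A\|_{L^2}^2\le C(\Omega,\lambda)$.
\end{proof}

\section{Proofs}\label{proofs}

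Constants in this section may depend on $\Omega$ and $\a$. They do not depend on $\F$, and they do not depend on $R$ unless this is indicated.

\medskip
{\bf\large Proof of Theorem~\ref{main}.} The proof has three steps.

\medskip
{\sc Step 1: the problem in $\Omega_R$.}
Let $R>2R_0$. Let $H_R$ be the space of solenoidal fields $\v\in W^{1,2}(\Omega_R)$ that vanish on $\partial\Omega$ and equal some constant vector $\bxi(\v)$ on $S_R$. It is a Hilbert space with norm $\|\v\|=\|\nabla\v\|_{L^2(\Omega_R)}$. By \eqref{circle},
\begin{equation}\label{crude}
|\bxi(\v)|\le C\sqrt{\ln 2R}\,\|\v\| .
\end{equation}
Take $\A$ from Lemma~\ref{hopf} with $\varepsilon=1/4$, and take $\A=\0$ if $\a=\0$. We seek $\w=\A+\v$ with $\v\in H_R$ and
\begin{equation}\label{weak}
\int_{\Omega_R}\nabla\w:\nabla\bet-\int_{\Omega_R}(\w\cdot\nabla)\bet\cdot\w=\F\cdot\bxi(\bet)\qquad\text{for all }\bet\in H_R .
\end{equation}
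By the Riesz theorem, \eqref{weak} has the form $\v=T_\F(\v)$. The map $(\F,\v)\mapsto T_\F(\v)$ is continuous and compact, because $H_R$ embeds compactly in $L^4(\Omega_R)$.

Suppose that $\v=tT_\F(\v)$ with $0\le t\le1$, and take $\bet=\v$. We have
$$
\int_{\Omega_R}(\w\cdot\nabla)\v\cdot\v=\tfrac12|\bxi(\v)|^2\int_{S_R}\bxi(\v)\cdot\n\,ds=0 .
$$
Hence
$$
\|\v\|^2\le\bigl(\|\nabla\A\|_{L^2}+\|\A\|_{L^4}^2\bigr)\|\v\|+\tfrac14\|\v\|^2+|\F|\,|\bxi(\v)| ,
$$
and consequently
\begin{equation}\label{first}
\|\v\|^2\le C+2|\F|\,|\bxi(\v)| .
\end{equation}
Together with \eqref{crude}, this bounds $\|\v\|$ by a constant depending on $R$ and $|\F|$ but not on $t$. The Leray--Schauder degree of $I-T_\F$ on a large ball is therefore $1$, and \eqref{weak} has a solution.

Taking compactly supported $\bet$ in \eqref{weak} shows that $\w$ solves \eqref{NS} in $\Omega_R$ with some pressure. Taking $\bet=\bze$ as in \eqref{force} shows that $\cF(\w)=\F$.

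\medskip
{\sc Step 2: a bound independent of $R$.}
Let $\w=\A+\v$ be any solution of \eqref{weak}, and put $\bxi=\bxi(\v)$. Outside $B_{R_0}$ we have $\w=\v$, so $\bar\w(R)=\bxi$. By \eqref{circle}, $|\bar\w(R_0)|\le C\|\v\|$.

If $\bxi\ne\0$, apply Theorem~\ref{basic} with $r_1=R_0\geq1$ and $r_2=R$. Since $m\ge|\bxi|$, we get
\begin{equation}\label{xi}
|\bxi|^2\le C\,\ell(|\bxi|)\,\|\v\|^2 .
\end{equation}
Thus either $|\bxi|\le1$ or $|\bxi|\le C\|\v\|$. In both cases \eqref{first} gives
\begin{equation}\label{uniform}
|\bxi|^2+\int_{\Omega_R}|\nabla\w|^2\le C(1+|\F|^2).
\end{equation}

\medskip
{\sc Step 3: the limit.}
Take $R_k\to\infty$ and solutions $\w_k$ of \eqref{weak} in $\Omega_{R_k}$, with outer values $\bxi_k$. By \eqref{uniform} and the Poincar\'e inequality, along a subsequence $\bxi_k\to\bxi$ and $\w_k\rightharpoonup\w$ in $W^{1,2}(\Omega_r)$ for every $r$.

The convergence is strong in $L^4(\Omega_r)$, so $\w$ solves \eqref{NS}, and $\w|_{\partial\Omega}=\a$. Lower semicontinuity gives $D(\w)\le C(1+|\F|^2)$. Finally, \eqref{force} gives $\cF(\w)=\lim\cF(\w_k)=\F$. \hfill$\square$

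\medskip
{\bf\large Proof of Theorem~\ref{noslip}.}
We keep the notation of Step 3, now with $\a=\0$. Put
$$D_k=\int_{\Omega_{R_k}}|\nabla\w_k|^2,\qquad D=D(\w).$$
Since $\cF(\w)=\F\ne\0$, we have $D>0$. Taking $\bet=\w_k$ in \eqref{weak} gives $D_k=\F\cdot\bxi_k$. Hence
\begin{equation}\label{limit}
0<D\le\lim D_k=\F\cdot\bxi ,
\end{equation}
and in particular $\bxi\ne\0$.

\medskip
{\sc Step 1: two-sided bounds for $D$.}
We use an elementary implication for positive $t$ and $f$:
\begin{equation}\label{elem}
t\le Cf\,\ell(t)\quad\Longrightarrow\quad t\le C'f\,\ell(f).
\end{equation}
It is clear if $t\le f$, and for $t>f$ it holds because $\ell$ is decreasing.

By \eqref{xi} and the identity $D_k=\F\cdot\bxi_k$, we have $|\bxi_k|\le C|\F|\,\ell(|\bxi_k|)$. So \eqref{elem} and \eqref{limit} yield
\begin{equation}\label{upper}
D\le C|\F|^2\ell(|\F|).
\end{equation}
For small $|\F|$, apply \eqref{Flog} with $L=|\F|^{-1/2}$. By \eqref{upper},
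$$LD\le C|\F|^{3/2}\ell(|\F|)=o(|\F|)\qquad\text{as }|\F|\to0,$$
so this term can be absorbed in the left-hand side of \eqref{Flog}. We conclude that, for a small $F_0=F_0(\Omega)>0$,
\begin{equation}\label{lower}
D\ge c|\F|^2\ell(|\F|)\qquad\text{if }|\F|\le F_0 .
\end{equation}

\medskip
{\sc Step 2: the case $\w_\infty\ne\0$.}
Lemma~\ref{energy} gives $D=\F\cdot\w_\infty$. Apply Theorem~\ref{basic} to $\w$ with $r_1=R_0$, and let $r_2\to\infty$. Together with \eqref{circle}, this gives
$$|\w_\infty|^2\le C\,\ell(|\w_\infty|)\,D\le C\,\ell(|\w_\infty|)\,|\F|\,|\w_\infty|.$$
The upper bound in (i) now follows from \eqref{elem}. The lower bound follows from \eqref{lower} and $D\le|\F||\w_\infty|$.

\medskip
{\sc Step 3: the case $\w_\infty=\0$.}
Fix $\rho>\max\{R_0,2/|\bxi|\}$, and apply Theorem~\ref{basic} to $\w_k$ in the annulus $\rho<|z|<R_k$. For large $k$ we have $\rho m\ge\rho|\bxi_k|\geq1$, and therefore
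$$
|\bxi_k-\bar\w_k(\rho)|^2\le C_*\ln3\,\Bigl(D_k-\int_{\Omega_\rho}|\nabla\w_k|^2\Bigr).
$$
Let first $k\to\infty$ and then $\rho\to\infty$. Since $\bar\w(\rho)\to\0$ and $\ln3<2$, we obtain
$$|\bxi|^2\le2C_*(\F\cdot\bxi-D).$$
It follows that
$$
D\le|\F||\bxi|-\frac{|\bxi|^2}{2C_*}\le\frac{C_*}2|\F|^2 .
$$
Decrease $F_0$ so that $c\,\ell(F_0)>C_*$. Then the last inequality contradicts \eqref{lower} whenever $|\F|\le F_0$, so $|\F|>F_0$.

Finally, $\w$ is a nonzero $D$-solution that vanishes on $\partial\Omega$ and at infinity. This is alternative (ii). \hfill$\square$

\medskip
{\bf\large Proof of Corollary~\ref{cor}.}
The conjecture excludes alternative (ii), so $\F\cdot\w_\infty=D(\w)>0$. If $|\w_\infty|\le\lambda$, then Lemma~\ref{energy} and \eqref{FM} give $|\F|\le C(\Omega,\lambda)$. Hence $|\w_\infty|\to\infty$ as $|\F|\to\infty$. \hfill$\square$

\medskip
{\bf\large Proof of Theorem~\ref{fall}.} Here $\a=\0$.

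\medskip
{\sc Case} (a). Let $\g=(\pm1,0)$ and $\F=-W\g$. Carry out Step 1 of the proof of Theorem~\ref{main} in the subspace of $H_R$ consisting of fields with $v_1$ even and $v_2$ odd in $y$.

For such $\w$, both sides of \eqref{weak} vanish on test fields of the opposite parity. Thus \eqref{weak} holds for all $\bet\in H_R$, and Steps 2 and 3 apply without change. They give a symmetric $D$-solution with $\cF(\w)=-W\g$.

By symmetry $\cM(\w)=0$. Also $\s^\bot\cdot\g=0$, because $\s$ is parallel to $\g$. So \eqref{FALL} holds.

\medskip
{\sc Case} (b). By \eqref{uniform} and \eqref{FM}, every solution of \eqref{weak} with $|\F|=|W|$ satisfies
$$|\cM(\w)|\le C_0(1+W^2),$$
where $C_0=C_0(\Omega)$ does not depend on $R$. Assume that $|\s|>C_0(1+W^2)$.

Let $\Gamma$ be one of the two closed half-circles of unit vectors joining the points $\g_\pm=\pm\s^\bot/|\s|$. Consider the family of equations
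$$\v=T_{-W\g}(\v),\qquad \g\in\Gamma .$$
For fixed $R$ their solutions are uniformly bounded and the degree is $1$. By the Leray--Schauder continuation theorem, there is a connected set of solutions $(\g,\w)$ that meets both $\{\g=\g_+\}$ and $\{\g=\g_-\}$.

The continuous function $\cM(\w)+\s^\bot\cdot\g$ is positive when $\g=\g_+$ and negative when $\g=\g_-$. Hence it vanishes at some point of this set.

Take such points $(\g_k,\w_k)$ for $R=R_k\to\infty$, and pass to a subsequence with $\g_k\to\g$. Step 3 of the proof of Theorem~\ref{main} and the continuity of $\cF$ and $\cM$ give a $D$-solution satisfying \eqref{FALL}, with $\g\in\Gamma$. The bound $|\cM(\w)|<|\s|$ persists in the limit, so $\g\ne\g_\pm$. The two half-circles therefore give two different directions.

\medskip
The proof of Theorem~\ref{noslip} applies to the solutions found in both cases. In case (b) the only change is that $D_k=-W\g_k\cdot\bxi_k$, which still converges to $\F\cdot\bxi$ with $\F=-W\g$. \hfill$\square$

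\begin{thebibliography}{99}

\bibitem{A88} C.~J. Amick, On Leray's problem of steady Navier--Stokes flow past a body in the plane, Acta Math. 161 (1988), 71--130.

\bibitem{FS67} R. Finn, D.~R. Smith, On the stationary solutions of the Navier--Stokes equations in two dimensions, Arch. Rational Mech. Anal. 25 (1967), 26--39.

\bibitem{G99} G.~P. Galdi, On the existence of symmetric steady-state solutions to the plane exterior Navier--Stokes problem for arbitrary large Reynolds number, Quad. Mat. 4 (1999), 1--25.

\bibitem{G02} G.~P. Galdi, On the motion of a rigid body in a viscous liquid: a mathematical analysis with applications, in: Handbook of Mathematical Fluid Dynamics, Vol.~I, North-Holland, 2002, 653--791.

\bibitem{G11} G.~P. Galdi, An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems, 2nd ed., Springer, 2011.

\bibitem{GKR23} J. Guillod, M. Korobkov, X. Ren, Existence and uniqueness for plane stationary Navier--Stokes flows with compactly supported force, Comm. Math. Phys. 397 (2023), 729--762.

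\bibitem{KPR19} M. Korobkov, K. Pileckas, R. Russo, On convergence of arbitrary $D$-solution of steady Navier--Stokes system in 2D exterior domains, Arch. Ration. Mech. Anal. 233 (2019), 385--407.

\bibitem{KPR21} M. Korobkov, K. Pileckas, R. Russo, Leray's plane steady state solutions are nontrivial, Adv. Math. 376 (2021), 107451.

\bibitem{KR22} M. Korobkov, X. Ren, Leray's plane stationary solutions at small Reynolds numbers, J. Math. Pures Appl. 158 (2022), 71--89.

\bibitem{KR25} M. Korobkov, X. Ren, On basic velocity estimates for the plane steady-state Navier--Stokes system and its applications, arXiv preprint, 2024.

\bibitem{L33} J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, J. Math. Pures Appl. 12 (1933), 1--82.

\bibitem{Sa99} L.~I. Sazonov, On the asymptotic behavior of the solution of the two-dimensional stationary problem of the flow past a body far from it, Math. Notes 65 (1999), 202--207.

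\bibitem{S87} D. Serre, Chute libre d'un solide dans un fluide visqueux incompressible. Existence, Japan J. Appl. Math. 4 (1987), 99--110.

\bibitem{Sm65} D.~R. Smith, Estimates at infinity for stationary solutions of the Navier--Stokes equations in two dimensions, Arch. Rational Mech. Anal. 20 (1965), 341--372.

\bibitem{W73} H.~F. Weinberger, On the steady fall of a body in a Navier--Stokes fluid, Proc. Sympos. Pure Math. 23 (1973), 421--439.

\bibitem{Z26} G. Zhang, An energy criterion for far-field matching of Leray's steady plane flows, arXiv:2612.42065.

\end{thebibliography}

\end{document}
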